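\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\e{\varepsilon}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\fD{\mathfrak D}
\def\fc{\mathfrak c}
\def\fh{\mathfrak h}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\diam{\operatorname{diam}}

\begin{document}
\title{\bf On the Liouville metric for log-concave fields and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider first passage percolation on $\Z^2$ with weights $e^{\xi\phi}$, where the field $\phi$ need not be Gaussian. Suppose that $\phi$ is uniformly log-concave, has the symmetries of the lattice, converges to the Gaussian free field, and obeys a matching exponential moment bound. We prove that the rescaled distance converges to the $\gamma$-Liouville quantum gravity metric, for every $\gamma\in(0,2)$ and $\xi=\gamma/d_\gamma$. The result applies to the Ginzburg--Landau $\nabla\phi$ interface models.
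\end{abstract}

\section{Introduction}

Liouville quantum gravity (LQG) is the random geometry obtained by exponentiating the planar Gaussian free field (GFF). Its volume measure is robust, since Gaussian multiplicative chaos has the same exponents for all logarithmically correlated Gaussian fields. Distances and diffusion are more delicate. For the GFF, both are governed by one exponent $d_\gamma>2$. Off the diagonal, the Liouville heat kernel decays like $\exp(-t^{-1/(d_\gamma-1)+o(1)})$ \cite{DZZ19,DG20}. Moreover, with
$$\xi=\frac{\gamma}{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2>2,$$
first passage percolation with weight $e^{\xi h}$, for a heat kernel mollification of the GFF $h$, converges to the \emph{Liouville metric} $\fD_h$ \cite{DDDF,DFGPS,GM}. See \cite{AKKM} for heat kernel bounds in terms of $\fD_h$ when $\gamma=\sqrt{8/3}$, and \cite{OAI} for recent work on $\fD_h$ as a limit of planar maps.

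These exponents are not shared by all logarithmically correlated fields. Ding, Zeitouni and Zhang \cite{DZZ18} showed that for the $k$-coarse modified branching random walk, with $k$ large and $\gamma<1/2$, the heat kernel exponent is close to $1/(1+\gamma^2/2)$. For small $\gamma$ this is not the GFF value \cite{DGos}. Ding and Zhang \cite{DZ} had found the same phenomenon for distances.

The covariances in those examples are bounded perturbations of that of the GFF, but the fields do not converge to the GFF. This leaves open the universality question in the form in which statistical mechanics poses it: if a lattice field converges to the GFF, does its geometry converge to LQG? A central limit theorem describes boundedly many scales at a time, whereas a distance depends on all scales down to the lattice.

Our goal is to answer this question positively for a class of log-concave fields. Let $\phi:\Z^2\to\R$ be a random field, viewed modulo additive constants. For a function $f$ and a finite set $S\subset\Z^2$, let $f_S$ be the average of $f$ over $S$, and let $\|f\|_S^2$ be the sum of $(f(x)-f(y))^2$ over the edges $\{x,y\}\subset S$. We make four assumptions.
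\begin{itemize}
\item[(H1)] The law of $\phi$ is invariant under the translations, rotations and reflections of $\Z^2$.
\item[(H2)] There is $\kappa>0$ such that, for every square $\Lambda\subset\Z^2$, the field $\phi|_\Lambda$ has a density $p_\Lambda$ for which $p_\Lambda(f)e^{\kappa\|f\|_\Lambda^2/2}$ is log-concave.
\item[(H3)] If $f\in C_c^\infty(\R^2)$ and $\int f=0$, then $\int\phi(\lfloor Nz\rfloor)f(z)dz$ converges in law to a centered Gaussian of variance $\iint\log\frac1{|z-w|}f(z)f(w)\,dz\,dw$.
\item[(H4)] For each $\e>0$ there is $C_\e$ such that $\E e^{2(\phi_{B'}-\phi_B)}\le C_\e2^{(2+\e)l}$ whenever $B'\subset B$ are dyadic squares whose sides have ratio $2^l$.
\end{itemize}
The length of a nearest-neighbor path $(x_1,\dots,x_m)$ is $\sum_ie^{\xi\phi(x_i)}$. Let $D_\phi(x,y)$ be the least length of a path from $x$ to $y$, and set
$$h_N(z)=\phi(\lfloor Nz\rfloor)-\phi_{[0,N)^2},\qquad D_N(z,w)=e^{-\xi\phi_{[0,N)^2}}D_\phi(\lfloor Nz\rfloor,\lfloor Nw\rfloor).$$
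Let $h$ be the whole-plane GFF with average zero on $[0,1)^2$. The main result is the following.

\begin{theorem}\label{main}
Suppose $0<\gamma<2$ and $\phi$ satisfies {\rm(H1)--(H4)}. There are constants $\fc_N=N^{\xi Q+o(1)}$ such that
$$(h_N,\ \fc_N^{-1}D_N)\longrightarrow(h,\ \fD_h)\quad\text{in law},$$
for the topology of $H^{-2}_{\rm loc}(\R^2)$ and that of locally uniform convergence on $\R^2\times\R^2$.
\end{theorem}

The principal example is the Ginzburg--Landau field. Let $V$ be even, with $V''$ Lipschitz and $0<\inf V''\le\sup V''<\infty$. Consider the translation-ergodic gradient Gibbs measure of zero tilt for the Hamiltonian $\sum_{x\sim y}V(\phi(x)-\phi(y))$, constructed in \cite{FS}. Its scaling limit is a multiple of the GFF \cite{NS,GOS}. We multiply $\phi$ by a constant, which preserves the class of potentials, so that (H3) holds.

\begin{theorem}\label{GL}
Every such Ginzburg--Landau field satisfies {\rm(H1)--(H4)}. Consequently, for every $\gamma\in(0,2)$, its first passage metric converges to the Liouville metric.
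\end{theorem}

\begin{remark}
Quadratic $V$ gives the discrete GFF. For that field, Ding and Dunlap \cite{DD} proved tightness for small $\xi$, and Ang \cite{Ang} identified the distance exponent. For non-quadratic $V$ we know of no earlier result, even on the exponent. By \cite{DZ}, a logarithmic covariance with bounded error cannot replace (H3), even if one asks only for the exponent. We do not treat $\gamma=2$, or the heat kernel of the lattice walk.
\end{remark}

\noindent{\bf Heuristic.} The existing constructions of $\fD_h$ use independence of the field across regions and scales. We use instead one consequence of (H2): two events of probability at least $e^{-t}$ contain configurations that differ by a function of Dirichlet energy $O(1+t)$. If small boxes have polynomially small diameter, adding such a function changes distances by a controlled factor.

Suppose that, at all smaller scales, long and short crossings of rectangles are comparable within a factor $e^a$. Then at the current scale each crossing length is deterministic up to a factor $e^{o(a)}$. A gluing argument turns short crossings into long ones and recovers the factor $e^a$. To recover the tail bounds, we note that a function has little energy in at least one of many disjoint strips. This induction gives tightness. Applying (H2) conditionally on block averages then shows that every limit is a local function of the limiting GFF, and the uniqueness theorem of Gwynne and Miller \cite{GM} identifies it.

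Several ideas are borrowed. Playing concentration against a Russo--Seymour--Welsh estimate, using that a geodesic spreads its length over many boxes, is the scheme of \cite{DD,DDDF}. Joining two arms by a much smaller crossing is adapted from the quasi-crossings of K\"ohler-Schindler and Tassion \cite{KST}. The proof of (H4) for Ginzburg--Landau fields follows the use of Miller's coupling \cite{Mil} by Belius and Wu \cite{BW}.

\medskip
\noindent{\bf Structure of the paper.} Section~\ref{prelim} contains the concentration and stability lemmas, and the facts we quote about LQG. Section~\ref{coarse} transfers a lower bound on the distance exponent from the GFF to $\phi$. Tightness is proved in Section~\ref{tight}. Theorems~\ref{main} and~\ref{GL} are proved in Sections~\ref{ident} and~\ref{secGL}.

\medskip
\noindent{\bf Notation convention.} Let $B_n=[0,2^n)^2\cap\Z^2$. An \emph{$n$-box} is a translate of $B_n$ by an element of $2^n\Z^2$. For a box $B$, let $B^*$ be the concentric square of three times the side. A path \emph{escapes from} $B$ if it joins $B$ to the inner boundary of $B^*$ within $B^*$. We write $\diam_\psi(B)$ for the diameter of $B$ with weights $e^{\xi\psi}$, using only paths in $B$. Constants $C,C_1,C_2$ depend only on $\gamma$ and the law of $\phi$, and further dependence is shown by subscripts. We fix
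$$\chi=\xi Q\log2,\qquad c=\tfrac12\xi(Q-2)\log2>0.$$

\section{Preliminaries}\label{prelim}

Subsection~\ref{conc} records the consequences of (H2). Subsection~\ref{stab} is deterministic, and Subsection~\ref{LQG} reviews the Liouville metric.

\subsection{Concentration}\label{conc}

The first part of the next lemma is Maurey's argument \cite{Mau}.

\begin{lemma}\label{twoset}
Let $\Lambda$ be a square, and let $\cA,\cB$ be Borel sets of functions on $\Lambda$ modulo constants.

{\rm(i)} If both have probability at least $e^{-t}$, there are $\psi\in\cA$ and $\psi+f\in\cB$ with $\|f\|_\Lambda^2\le C(1+t)$.

{\rm(ii)} Let $X$ be a linear map onto a Euclidean space, and let $\varrho$ be the density of $X(\phi)$, defined by integrating $p_\Lambda$ over fibers. Suppose $\varrho(x)\varrho(x')>0$, and that $\P(\cA\mid X=x)$ and $\P(\cB\mid X=x')$ are at least $e^{-t}$. Then there are $\psi\in\cA\cap\{X=x\}$ and $\psi+f\in\cB\cap\{X=x'\}$ with
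$$\|f\|_\Lambda^2\le C\Big(1+t+\log\frac{\varrho((x+x')/2)}{\sqrt{\varrho(x)\varrho(x')}}\Big).$$
\end{lemma}
\begin{proof}
By (H2), $p_\Lambda(\frac{\psi+\psi'}2)\ge e^{\kappa\|\psi-\psi'\|_\Lambda^2/8}\sqrt{p_\Lambda(\psi)p_\Lambda(\psi')}$. If $d$ is the distance between $\cA$ and $\cB$, the Pr\'ekopa--Leindler inequality gives $1\ge e^{\kappa d^2/8}e^{-t}$. For (ii), let $d$ be the distance between the two slices, and apply the same inequality on the parallel fibers over $x$, $x'$ and $(x+x')/2$. It gives $\varrho(\frac{x+x'}2)\ge e^{\kappa d^2/8}e^{-t}\sqrt{\varrho(x)\varrho(x')}$.
\end{proof}

Call $F$ \emph{$L$-Lipschitz} if $|F(\psi+f)-F(\psi)|\le L\|f\|_\Lambda$ for some square $\Lambda$ and all $\psi,f$. Part (i) gives concentration about the median, and hence
\begin{equation}\label{subg}
\P\big(|F(\phi)-\E F(\phi)|\ge Lt\big)\le2e^{-t^2/C}.
\end{equation}
By (H1), all increments of $\phi$ have mean zero. By the Poincar\'e inequality, the difference of the averages over two squares of side $s$ at distance at most $Ls$ is $C_L$-Lipschitz. For nested boxes we have the following bound.

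\begin{lemma}\label{res}
If $B'$ is an $(n-l)$-box inside the $n$-box $B$, then $|f_{B'}-f_B|\le C\sqrt l\,\|f\|_B$.
\end{lemma}
\begin{proof}
Let $B=B^0\supset\dots\supset B^l=B'$ be the intermediate boxes, of sides $s_i$. Summing along rows and columns gives $|f_{B^{i+1}}-f_{B^i}|\le Cs_i^{-1}\sum_{e\subset B^i}|\nabla f(e)|$. Add these bounds. The total coefficient of an edge $e$ is at most $C/s_i$, where $i<l$ is the largest index with $e\subset B^i$. The squares of the coefficients sum to at most $Cl$, and Cauchy--Schwarz concludes.
\end{proof}

By \eqref{subg} and the Poincar\'e inequality, $\E(\int h_Nf)^2\le C_L\|f\|_{L^2}^2$ for $f$ supported in $[-L,L]^2$. Together with (H3), this shows that $h_N\to h$ in law in $H^{-2}_{\rm loc}$, jointly with the averages over any finite family of squares.

\subsection{Stability of distances}\label{stab}

Let $T$ be a rectangle made of $n$-boxes, and let $u\in\R$ and $A\ge1$. We say that $\psi$ is \emph{$(u,A)$-regular} on $T$ if
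$$\diam_\psi(B)\le e^{u+A-cl}\quad\text{for all $0\le l\le n$ and all $(n-l)$-boxes $B\subset T$}.$$

\begin{lemma}\label{stable}
There is a function $\Xi(k,A,t)$, increasing in $t$ and satisfying
$$\Xi(0,A,t)\le C(1+t\sqrt A+t^2),\qquad\lim_{k\to\infty}\Xi(k,A,t)=0,$$
with the following property. Let $D(\psi)$ be the distance within $T$ between two given subsets of $T$, and let $\psi$ be $(u,A)$-regular on $T$. Given $f$ and $0\le k\le n$, let $f^+$ and $f^-$ be the largest and smallest averages of $f$ over the $(n-k)$-boxes of $T$. Write $\Xi=\Xi(k,A,\|f\|_T)$. Then:

{\rm(i)} $\log D(\psi+f)\le\max(\log D(\psi),u)+\xi f^++\Xi$.

{\rm(ii)} If $\log D(\psi)\ge u$, then $\log D(\psi+f)\ge\log D(\psi)+\xi f^--\Xi$.
\end{lemma}
\begin{proof}
Let $t=\|f\|_T$, and let $g(x)$ be $f(x)$ minus the average of $f$ over the $(n-k)$-box containing $x$. Let $\pi$ be a measure on $T$ of mass at most one such that
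\begin{equation}\label{frost}
\pi(B)\le e^{A-cl}\quad\text{for all $l$ and all $(n-l)$-boxes }B\subset T.
\end{equation}
We first bound $\int e^{\xi|g|}d\pi$, in the manner of a Moser--Trudinger inequality.

Put $l_0=\lceil A/c\rceil$ and $l_1=\max(k,l_0)$. For $l\ge l_1$, call an $(n-l)$-box $B$ \emph{heavy} if $\|f\|_B>te^{-c(l-l_0)/4}$. There are at most $e^{c(l-l_0)/2}$ heavy $(n-l)$-boxes, so their total mass is at most $e^{-c(l-l_0)/2}$. If $x$ lies in no heavy box, Lemma~\ref{res} gives
$$|g(x)|\le Ct\sqrt{l_1-k}+Cte^{-c(l_1-l_0)/4}.$$
If the smallest heavy box containing $x$ is an $(n-l)$-box, it gives $|g(x)|\le Ct\sqrt{l+1}$. Therefore
$$\int e^{\xi|g|}d\pi\le\exp\Big(Ct\sqrt{l_1-k}+Cte^{-c(l_1-l_0)/4}\Big)+\sum_{l\ge l_1}e^{Ct\sqrt{l+1}-c(l-l_0)/2}=:e^{\Xi(k,A,t)}.$$
This $\Xi$ has the stated properties. For the bound at $k=0$, use $\sqrt{l+1}\le\sqrt{l_0+1}+\sqrt{l-l_0}$.

Write $w=e^{\xi\psi}$ and $D=D(\psi)$. The part of a $\psi$-geodesic between its first and last visits to a box $B$ has length at most $\diam_\psi(B)$. So the measure $\pi=w/\max(D,e^u)$ on the geodesic satisfies \eqref{frost}. Measuring this path with the weights of $\psi+f$ proves (i).

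For (ii), let $(x_1,\dots,x_m)$ be any path in $T$ from the first set to the second. Let $d(x)$ be the $\psi$-distance in $T$ from the first set to $x$. Put $M_0=0$ and $M_i=\min(D,\max_{i'\le i}d(x_{i'}))$, and define the probability measure
$$\pi=D^{-1}\sum_i(M_i-M_{i-1})\delta_{x_i}.$$
The intervals $(M_{i-1},M_i]$ are disjoint, and the $i$-th lies in $[d(x_i)-w(x_i),d(x_i)]$. For $x,y\in B$ we have $d(x)-(d(y)-w(y))\le\diam_\psi(B)$. Hence $\pi(B)\le\diam_\psi(B)/D$, and \eqref{frost} holds. Finally, by Cauchy--Schwarz,
$$\sum_iw(x_i)e^{\xi f(x_i)}\ge De^{\xi f^-}\int e^{-\xi|g|}d\pi\ge De^{\xi f^--\Xi}.\qedhere$$
\end{proof}

\subsection{The Liouville metric}\label{LQG}

For a length metric $D$ and a continuous $f$, let $e^{\xi f}\cdot D$ be the length metric whose length element is $e^{\xi f}$ times that of $D$. Following \cite{DFGPS}, a \emph{weak $\gamma$-LQG metric} is a measurable map $\fh\mapsto D_{\fh}$, from distributions to metrics on $\R^2$ that induce the Euclidean topology, with the properties below. In I--IV, $\fh$ is any whole-plane GFF plus a possibly random continuous function, and the statements hold almost surely.
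\begin{itemize}
\item[I.] $D_{\fh}$ is a length metric.
\item[II.] For each open $O$, the internal metric of $D_{\fh}$ on $O$ is determined by $\fh|_O$.
\item[III.] $D_{\fh+f}=e^{\xi f}\cdot D_{\fh}$ for all continuous $f$ simultaneously.
\item[IV.] For each $z$, $D_{\fh(\cdot+z)}=D_{\fh}(\cdot+z,\cdot+z)$.
\item[V.] Let $h^\circ_r(z)$ be the circle average of the GFF. There are $b_r>0$ such that the metrics $b_r^{-1}e^{-\xi h^\circ_r(0)}D_h(r\cdot,r\cdot)$, $r>0$, are tight, and all their limits in law are metrics inducing the Euclidean topology. For some $L$, one has $L^{-1}\delta^L\le b_{\delta r}/b_r\le L\delta^{-L}$ for all $r>0$ and $\delta\in(0,1)$.
\end{itemize}

\begin{theorem}[{\cite[Theorem 1.2 and Section 1.4]{GM}}]\label{uniq}
Every weak $\gamma$-LQG metric satisfies $D_h=\lambda\fD_h$ almost surely, for a deterministic $\lambda>0$. Moreover, for each $\theta>0$, almost surely $\fD_h(\theta\cdot,\theta\cdot)=\theta^{\xi Q}\fD_{h(\theta\cdot)}$.
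\end{theorem}

We need one estimate for the GFF. A \emph{chain} is a sequence of distinct dyadic squares of equal size in which consecutive squares share a side.

\begin{lemma}\label{GFFinput}
Fix a square annulus and $\e>0$. With probability tending to one as $K\to\infty$, every chain $\Gamma$ of squares of side $2^{-K}$ that crosses the annulus satisfies $\sum_{B\in\Gamma}e^{\xi h_B}\ge e^{(\chi-\e)K}$.
\end{lemma}
\begin{proof}
Let $r=2^{-K}$. By \cite[Theorem 1.5]{DG20}, the infimum of $\int_Pe^{\xi h^\circ_r(z)}|dz|$ over paths $P$ across a fixed annulus is $r^{1-\xi Q+o(1)}$ in probability. By scaling and the Dudley and Borell inequalities, $\sup_{z\in B}|h^\circ_r(z)-h_B|$ has Gaussian tails, uniformly over squares $B$ of side $r$. Its maximum over the $O(4^K)$ relevant squares is thus $O(\sqrt K)$ in probability. Apply the quoted bound, for a slightly narrower annulus, to the polygonal line through the centers of $\Gamma$.
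\end{proof}

\section{Lengths in the coarse field}\label{coarse}

For a path $P$, let $\ell_m(P)$ be the sum of $e^{\xi\phi_B}$ over the $m$-boxes $B$ that meet $P$. Assumption (H3) controls $\ell_m$ only for paths whose size is a bounded multiple of $2^m$. This section removes that restriction.

\begin{prop}\label{coarseprop}
For $\e,p>0$ there is $C_{\e,p}$ such that, for all $0\le m\le n$, the following holds with probability at least $1-p$. Every path $P$ escaping from $B_n$ satisfies
$$\log\ell_m(P)\ge\xi\phi_{B_n}+(\chi-\e)(n-m)-C_{\e,p}.$$
\end{prop}
\begin{proof}
Let $M\ge4$ be a power of two and let $2^K\ge8M$. Both are chosen below. We define $Y(B)$ for $(m+iK)$-boxes by recursion on $i$, starting from $Y=0$ on $m$-boxes.

Given an $(m+iK)$-box $B$ with $i\ge1$, divide $B^*\setminus B$ into $M$ concentric square rings $R_1,\dots,R_M$ of equal width. Let $\mathcal C_v$ be the set of chains of $(m+(i-1)K)$-boxes that lie in, and cross, the middle half of $R_v$. Every box $B'$ of such a chain has $(B')^*\subset R_v$. Put
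$$Y(B)=-\log9+\frac1M\sum_{v=1}^M\log\min_{\Gamma\in\mathcal C_v}\sum_{B'\in\Gamma}e^{Y(B')+\xi(\phi_{B'}-\phi_B)}.$$
For each $v$, a path $P$ escaping from $B$ meets all boxes of some $\Gamma\in\mathcal C_v$, and contains an escape from each of them. An $m$-box lies in at most nine of the squares $(B')^*$. By induction,
\begin{equation}\label{Ylower}
\log\ell_m(P)\ge\xi\phi_B+Y(B).
\end{equation}

We claim that adding $f$ to the field changes $Y(B)$ by at most $L\|f\|_{B^*}$, where
$$L=C\big(\sqrt{K/M}+\sqrt{\log M}\big).$$
For $B'\subset R_v$, pass through the box of $R_v$ that contains $B'$ and whose side is the width of $R_v$. Lemma~\ref{res} gives
$$|f_{B'}-f_B|\le C\sqrt K\|f\|_{R_v}+C\sqrt{\log M}\|f\|_{B^*}.$$
Also $M^{-1}\sum_v\|f\|_{R_v}\le M^{-1/2}\|f\|_{B^*}$. So if the claim holds for the boxes $B'$, it holds for $B$ with constant $(L+C\sqrt K)/\sqrt M+C\sqrt{\log M}$. Since $M\ge4$, this is at most $L$ when the constant in $L$ is large. The claim follows.

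Let $y_i=\E Y(B_{m+iK})$, and let $Z_v(B)=\log\min_{\Gamma\in\mathcal C_v}\sum_{B'\in\Gamma}e^{\xi(\phi_{B'}-\phi_B)}$. There are at most $9\cdot4^K$ boxes $B'$, so \eqref{subg} gives $\E\min_{B'}Y(B')\ge y_{i-1}-CL\sqrt K$. Thus
$$y_i\ge y_{i-1}+\min_v\E Z_v(B_{m+iK})-CL\sqrt K-\log9.$$
Fix $M$ so large that $CL\sqrt K+\log9\le\e K/2$ for all large $K$.

The variables $Z_v/K$ are bounded in $L^2$, by \eqref{subg} and Lemma~\ref{res}. As the side of $B$ tends to infinity with $K$ fixed, $\E Z_v(B)$ therefore converges to its value for the GFF. By Lemma~\ref{GFFinput} and the same $L^2$ bound, we can fix $K$ so that all these limits exceed $(\chi-\e/2)K$. Then $y_i\ge y_{i-1}+(\chi-\e)K$ once $m+iK$ exceeds a constant, and $y_i\ge y_{i-1}-C_\e$ always. Hence $y_i\ge(\chi-\e)iK-C_\e$.

Take $i=\lfloor(n-m)/K\rfloor$. A path escaping from $B_n$ contains an escape from one of the at most $4^K$ boxes of level $m+iK$ in $B_n$. The result follows from \eqref{Ylower} and \eqref{subg}.
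\end{proof}

\section{Tightness}\label{tight}

Subsection~\ref{crossing} contains the main induction. In Subsection~\ref{sublim} we extract limiting metrics.

\subsection{Crossing estimates}\label{crossing}

Let $R_n(p,q)=[0,p2^n)\times[0,q2^n)$. A \emph{crossing} of it is a path inside it from its left column to its right column. A \emph{copy} is its image under a lattice symmetry, with the corresponding crossings. Set
\begin{align*}
X_n(p,q)&=\log(\text{least length of a crossing of }R_n(p,q))-\xi\phi_{B_n},\\
X_n^*&=\log(\text{least length of a path escaping from }B_n)-\xi\phi_{B_n}.
\end{align*}
Let $e_n$ be a median of $X_n(6,8)$, and put $e_n=e_0$ for $n<0$. Fix $\e\in(0,1)$ with $(5+\xi)\e\le c$.

\begin{prop}\label{induct}
There are $j\in\mathbb N$ and $a,\delta>0$ such that, for all $n\ge-j$ and $t\ge0$,
\begin{align}
\P\big(X_{n+j}(2,1)>e_n+2a+\e t\big)&\le e^{-t},\label{U}\\
\P\big(X^*_{n+j}<e_n-\delta a-\e t\big)&\le e^{-t},\label{L}
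\end{align}
and, for all $n\ge0$,
\begin{equation}\label{G}
\P\big(X_n(11,10)\le e_n+a\big)\ge1/2.
\end{equation}
\end{prop}
\begin{proof}
The constants are chosen in the following order. First, $\eta\in(0,1/2)$ is fixed in Step 4, and $\delta=\min(c\eta/5,1/2)$. Then $j\ge6$ is fixed in Step 5. Finally $a$ is taken large. The symbol $o(\cdot)$ and the words \emph{with high probability} refer to $a\to\infty$, uniformly in $n$.

For $-j\le n<0$, the bounds \eqref{U} and \eqref{L} concern finitely many Lipschitz functions of $\phi$, so they hold for large $a$ by \eqref{subg}. Let $n\ge0$, and assume all the assertions for smaller indices. The conclusions of Steps 1--3 are then available at every scale up to $n$.

\medskip
\noindent{\bf Step 1: growth of the medians.} We claim that
\begin{equation}\label{S}
e_n\ge e_{n-l-j}+(\chi-3\e)l-2\delta a,\qquad0\le l\le n.
\end{equation}
Apply \eqref{L} with $t=2l+10$ to the $48\cdot4^l$ boxes $B$ of level $n-l$ in $R_n(6,8)$. With probability at least $0.9$, every escape from every such $B$ has length at least
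$$\exp\big(e_{n-l-j}-\delta a-\e(2l+10)+\xi\phi_B\big).$$
A crossing $P$ of $R_n(6,8)$ contains an escape from each of these boxes that it meets, and each vertex is used by at most nine such escapes. It also contains an escape from one of the $48$ boxes of level $n$, so Proposition~\ref{coarseprop} bounds $\ell_{n-l}(P)$ from below. With probability greater than $1/2$ we get
$$X_n(6,8)\ge e_{n-l-j}+(\chi-3\e)l-\delta a-C.$$
This proves \eqref{S} for large $a$. Note that $\chi-3\e\ge c$.

\medskip
\noindent{\bf Step 2: regularity.} Let $W=[-2^{n+j+1},2^{n+j+1})^2$. Call a configuration $\psi$ \emph{regular} if it is $(u,A)$-regular on $W$, viewed as a union of $n$-boxes, with
$$u=e_n-a+\xi\psi_{B_n},\qquad A=(6+\xi)a.$$
We claim that $\phi$ is regular with probability at least $1-C_je^{-a}$.

By (H4), Markov's inequality and \eqref{subg}, outside probability $C_je^{-a}$ we have
$$\phi_B-\phi_{B_n}\le(2+\e)l\log2+a$$
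for all $l$ and all $(n-l)$-boxes $B\subset W$. Apply \eqref{U} with $t=2l+a$ to each pair of adjacent $(n-l)$-boxes in $W$. The total failure probability is again at most $C_je^{-a}$. By \eqref{S} and the choice of $\e$, every such pair then has a lengthwise crossing of length at most
$$\exp\big(e_n+\xi\phi_{B_n}+(4+\xi)a-cl\big).$$

To a box of side at least two, attach these crossings of its top, bottom, left and right halves. To a $0$-box attach its vertex. The set attached to a box is connected, and it meets the sets attached to the four children of the box. Two vertices of $B$ are therefore joined through the sets attached to their ancestors within $B$. Summing a geometric series proves the claim.

\medskip
\noindent{\bf Step 3: concentration.} Let $X=\log D(\phi)-\xi\phi_{B_n}$, where $D$ is the distance between two sets within a rectangle $T\subset W$ made of $n$-boxes. Fix $\theta\in(0,1/2]$. We claim that, for large $a$ and all $x\ge e_n-a$,
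\begin{equation}\label{K}
\P(X\le x)\ge e^{-\theta a}\quad\Longrightarrow\quad\P\big(X>x+C_1\sqrt\theta\,a\big)\le2e^{-\theta a},
\end{equation}
where $C_1$ depends on neither $j$ nor $\theta$.

Suppose that $b>0$ and that the event $\{\phi\text{ regular},\ X>x+b\}$ has probability at least $e^{-\theta a}$. Lemma~\ref{twoset} gives $\psi$ in this event, and $f$ with $\|f\|_W^2\le C\theta a$, such that $X(\psi+f)\le x$. Lemma~\ref{stable}(ii) with $k=0$ gives
$$b\le C_j\sqrt{\theta a}+C\big(1+\sqrt{\theta aA}+\theta a\big)<C_1\sqrt\theta\,a$$
for large $a$. Together with Step 2, this proves \eqref{K}.

Apply \eqref{K} at $x=e_n$, and its contrapositive at $x=e_n-2C_1\sqrt\theta\,a$, with $\theta$ arbitrarily small. We obtain
\begin{equation}\label{easy}
X_n(6,8)=e_n+o(a)\quad\text{with high probability}.
\end{equation}
Crossings of two horizontal translates of $R_n(11,10)$, shifted by one $n$-box, are joined by a crossing of a rotated copy that covers their common square. We refer to this as \emph{gluing}. By \eqref{K} and gluing, at any scale $m\le n$ at which \eqref{G} holds, and for each fixed $p$,
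\begin{equation}\label{hard}
X_m(p,10)\le e_m+a+o(a)\quad\text{with high probability}.
\end{equation}

\medskip
\noindent{\bf Step 4: proof of \eqref{G}.} Let $k=\lfloor\eta a\rfloor$. By Lemma~\ref{res} and \eqref{subg}, with high probability
\begin{equation}\label{osc}
|\phi_B-\phi_{B_n}|\le Ck\quad\text{for all boxes $B\subset R_n(11,10)$ of level }\max(n-k,0).
\end{equation}
If $n<k$, this gives $e_n\ge-Ck$, and a straight path gives $X_n(11,10)\le e_n+C_2k$ with high probability. We take $C_2$ large enough for Case 1 below as well, and fix $\eta$ so that
$$3C_1\sqrt\eta+C_2\eta\le1/2.$$
This settles $n<k$.

Now let $m=n-k\ge0$ and $s=2^m$. By \eqref{S} with $l=k-j$, and the choice of $\delta$,
\begin{equation}\label{gain}
e_m\le e_n-c\eta a/2.
\end{equation}
Put $x=e_n+2C_1\sqrt\eta\,a$. There are two cases.

\smallskip
\emph{Case 1: $\P(X_m(11,10)\le x)\ge1/10$.} By \eqref{K} at scale $m$, we have $X_m(11,10)\le e_n+3C_1\sqrt\eta\,a$ outside probability $2e^{-\eta a}$. Gluing at most $22\cdot2^k$ copies of $R_m(11,10)$ produces a crossing of $R_n(11,10)$. Since $2^ke^{-\eta a}\to0$, a union bound and \eqref{osc} give, with high probability,
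$$X_n(11,10)\le e_n+3C_1\sqrt\eta\,a+C_2k\le e_n+a.$$

\smallskip
\emph{Case 2: $\P(X_m(11,10)\le x)<1/10$.} Divide the left column of $R_n(6,8)$ into $8\cdot2^k$ intervals of length $s$. For one of them, say $\{0\}\times I$, a crossing that starts there and has length at most $\exp(e_n+\xi\phi_{B_n})$ exists with probability at least $2^{-k}/16\ge e^{-\eta a}$. By \eqref{K}, with high probability there is a crossing $P_+$ from $\{0\}\times I$ of length at most
$$\exp\big(e_n+C_1\sqrt\eta\,a+\xi\phi_{B_n}\big).$$

Extend $I$ by $11s$ at both ends to an interval $J$, and let $S=[0,10s)\times J$. By reflection in the vertical axis of $S$, with high probability there is an analogous path $P_-$ that starts in $\{10s-1\}\times I$ and runs to the left. The remainder of this case involves boundedly many box averages. With high probability they differ from each other by $o(a)$, since the differences have variance $O(k)$.

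The parts of $S$ above and below $[0,10s)\times I$ are rotated copies of $R_m(11,10)$. With probability at least $4/5-o(1)$, all crossings of both copies are longer than $P_+$ and $P_-$. On this event neither path can reach the top or bottom row of $S$ before it has crossed $S$ horizontally. Also, $P_+$ never goes to the left of $S$, and $P_-$ never goes to the right of $S$. Hence both paths contain horizontal crossings of $S$.

By \eqref{hard} at scale $m$ and \eqref{gain}, with high probability $S$ has a vertical crossing of length at most
$$\exp\big(e_n+(1-c\eta/2)a+o(a)+\xi\phi_{B_n}\big).$$
This crossing meets both $P_+$ and $P_-$. Since $11s\le2^n$, the union of the three paths contains a crossing of $[-5\cdot2^n,6\cdot2^n)\times[-2^n,9\cdot2^n)$, which is a translate of $R_n(11,10)$. So, with probability at least $4/5-o(1)$,
$$X_n(11,10)\le e_n+\max\big(C_1\sqrt\eta,\,1-c\eta/2\big)a+o(a)\le e_n+a.$$
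This proves \eqref{G}.

\medskip
\noindent{\bf Step 5: proof of \eqref{U} and \eqref{L}.} Write $\hat B=B_{n+j}$. The rectangle $R_{n+j}(2,1)$ contains $\lfloor2^j/10\rfloor$ disjoint translates of $R_n(2^{j+1},10)$, which we call strips. Let $\cG$ be the event that:
\begin{itemize}
\item $\phi$ is regular, and $\xi|\phi_{\hat B}-\phi_{B_n}|\le a/2$;
\item each strip has a crossing of length at most $\exp(e_n+3a/2+\xi\phi_{\hat B})$;
\item in each copy of $R_n(6,8)$ made of $n$-boxes of $W$, all crossings have length at least $\exp(e_n-\delta a/2+\xi\phi_{\hat B})$.
\end{itemize}
By Step 2, \eqref{easy} and \eqref{hard}, $\P(\cG)\ge1/2$ for large $a$.

Suppose that the event in \eqref{U} or in \eqref{L} has probability greater than $e^{-t}$. By Lemma~\ref{twoset}, it contains some $\psi+f$ with $\psi\in\cG$ and $\|f\|_W^2\le C(1+t)$. Let $T\subset W$ be a rectangle of $n$-boxes with
\begin{equation}\label{small}
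\|f\|_T^2\le40\cdot2^{-j}\|f\|_W^2.
\end{equation}
The error terms in Lemma~\ref{stable} with $k=0$ then satisfy
\begin{align*}
\xi|f^\pm-f_{\hat B}|+\Xi&\le C\sqrt{j(1+t)}+C\Big(1+\sqrt{2^{-j}a(1+t)}+2^{-j}(1+t)\Big)\\
&\le\e t+\delta a/2.
\end{align*}
Here $C$ does not depend on $j$. The last inequality therefore holds for all $t\ge0$ if we first fix $j$ large in terms of $\e$ and $\delta$, and then take $a$ large.

Some strip satisfies \eqref{small}. Lemma~\ref{stable}(i) shows that $X_{n+j}(2,1)\le e_n+2a+\e t$ for the configuration $\psi+f$.

Next, $\hat B^*\setminus\hat B$ contains $\lfloor2^j/20\rfloor$ disjoint concentric rings of width $20\cdot2^n$. In one of them, every rectangle satisfies \eqref{small}. Follow a path escaping from $\hat B$, from a vertex in the middle of that ring, until a side of its bounding box first has $7\cdot2^n$ vertices. This piece crosses six consecutive columns of $n$-boxes within eight rows, or the same with rows and columns exchanged. It thus contains a crossing of a copy of $R_n(6,8)$ inside the ring. Lemma~\ref{stable}(ii) shows that $X^*_{n+j}\ge e_n-\delta a-\e t$ for $\psi+f$.

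So $\psi+f$ belongs to neither event. This contradiction completes the induction.
\end{proof}

\subsection{Subsequential limits}\label{sublim}

From now on $j$, $a$ and $\delta$ are fixed. Put $\hat D_n=e^{-e_n}D_{2^n}$.

\begin{cor}\label{limits}
{\rm(i)} For each integer $L$, the least $A$ such that $\phi$ is $(e_n+\xi\phi_{B_n},A)$-regular on $[-L2^n,L2^n)^2$ is tight in $n$.

{\rm(ii)} For all $n,l\ge0$, $|e_{n+1}-e_n|\le C$ and $e_{n+l}-e_n\ge cl-C$.

{\rm(iii)} Every subsequence of $(\hat D_n)$ has a further subsequence converging in law. Every limit $D$ is almost surely a geodesic metric that induces the Euclidean topology, and $D(0,z)\to\infty$ as $|z|\to\infty$.
\end{cor}
\begin{proof}
For (i), repeat the union bounds of Step 2 in the given square, with failure probability $C_Le^{-t}$ in place of $C_je^{-a}$.

By (i), $e_{n+i}\le e_n+C_i$. For $i\ge j$, a crossing of $R_{n+i}(6,8)$ contains an escape from one of boundedly many $(n+j)$-boxes, so \eqref{L} gives $e_{n+i}\ge e_n-C_i$. Thus $e_n$ and $e_{n+1}$ are both within $C$ of $e_{n+j+1}$. The second bound in (ii) now follows from \eqref{S}.

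By (i), the functions $\hat D_n$ are locally bounded and asymptotically equicontinuous in probability, and the normalized vertex weights tend to zero locally uniformly. So subsequential limits exist and are continuous pseudometrics. By \eqref{L} and (ii), $X_n^*-e_n$ is tight from below. Apply this to the $(n-l)$-boxes in a bounded window, for each fixed $l$. It shows that a limit is positive off the diagonal.

Apply it also to $B_{n+l}$. Since $e_{n+l}-e_n\ge cl-C$, while $\phi_{B_{n+l}}-\phi_{B_n}$ has variance $O(l)$, the normalized escape length tends to infinity in probability as $l\to\infty$, uniformly in $n$. Hence $D(0,z)\to\infty$, so $D$ is complete and induces the Euclidean topology. For the same reason, discrete geodesics between points of a compact set stay in a larger compact set with probability close to one. Their midpoints give midpoints for $D$, so $D$ is geodesic.
\end{proof}

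\section{Proof of Theorem~\ref{main}}\label{ident}

Fix a subsequence along which $(h_{2^n},\hat D_n)$ converges in law to a pair $(h,D)$, and $e_{n+i}-e_n$ converges for every $i\in\Z$. We show that $D$ comes from a weak $\gamma$-LQG metric.

Let $U$ be an open square with dyadic rational corners, and let $z\ne w$ be rational points of $U$. There are countably many such triples. For each of them set
$$F(D)=\min\big(D(z,w),D(z,\partial U)\big).$$

\begin{lemma}\label{local}
Almost surely $F(D)=\Psi(h)$, where $\Psi(\fh)$ is a positive Borel function of $\fh|_U$ with $\Psi(\fh+s)=e^{\xi s}\Psi(\fh)$ for constants $s$. For each smooth $f$, almost surely
\begin{equation}\label{weyl}
e^{\xi\inf_Uf}\,\Psi(h)\le\Psi(h+f)\le e^{\xi\sup_Uf}\,\Psi(h).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $f$ has compact support. Let $T$ be the lattice square corresponding to $2^nU$. It is made of $(n-k_0)$-boxes for a fixed $k_0$. Let $F_n$ be the distance in $T$ from $\lfloor2^nz\rfloor$ to the union of $\lfloor2^nw\rfloor$ and the inner boundary of $T$. Then
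$$Y_n=\log F_n-e_n-\xi\phi_T\quad\text{converges in law to}\quad Y=\log F(D)-\xi h_U.$$
Let $A_n$ be the least $A$ such that $\phi$ is $(\log F_n,A)$-regular on $T$. It is tight by Corollary~\ref{limits}, so along a further subsequence it converges to some $A$, jointly with the other variables.

For $k\ge1$, let $X_n^k$ be the vector of the differences $\phi_B-\phi_T$, over the $(n-k_0-k)$-boxes $B\subset T$. It converges to the corresponding vector $X^k(h)$, which is a nondegenerate Gaussian on the space of vectors with zero sum. Let $|\cdot|_k$ be its Cameron--Martin norm. Then $|X^k(f)|_k$ is at most the Cameron--Martin norm of $f$, for every $k$. The densities $\varrho_n$ of $X_n^k$ are log-concave by Pr\'ekopa's theorem. They therefore converge locally uniformly to the Gaussian density \cite[Proposition 2]{CS}, and
\begin{equation}\label{ratio}
\frac{\varrho_n((x+x')/2)}{\sqrt{\varrho_n(x)\varrho_n(x')}}\longrightarrow e^{|x-x'|_k^2/8}\quad\text{locally uniformly}.
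\end{equation}

Fix $s,s'\in\R$, $A_0>1$ and $p\in(0,1)$. Suppose that $x$ and $x'$ satisfy, for all small $r$,
\begin{equation}\label{balls}
\P\big(Y<s,\,A<A_0\ \big|\ |X^k(h)-x|_k<r\big)>p,\qquad\P\big(Y>s'\ \big|\ |X^k(h)-x'|_k<r\big)>p.
\end{equation}
These events are open, so for each such $r$ the same inequalities hold for the lattice variables when $n$ is large. They then hold conditionally on $X_n^k=x_n$ and on $X_n^k=x_n'$, for some points $x_n,x_n'$ of the two balls. By Lemma~\ref{twoset}(ii) and \eqref{ratio}, there are configurations in these two events and fibers whose difference has energy at most
$$t^2=C\big(1+\log(1/p)+|x-x'|_k^2\big).$$
Apply Lemma~\ref{stable}(i) to them, and let $r\to0$. We get
\begin{equation}\label{compare}
s'\le s+\xi\max_B(x'-x)_B+\Xi(k,A_0,t).
\end{equation}

Let $\nu(h,\cdot)$ be the conditional law of $(Y,A)$ given $h|_U$ modulo constants. The vectors $X^k(h)$ generate an increasing sequence of $\sigma$-fields whose limit is this conditioning. The laws of $h$ and $h+f$ modulo constants are equivalent. By martingale convergence and Lebesgue's differentiation theorem, the following therefore holds for almost every $h$ and all rational $s,s',A_0,p$. If
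$$\nu(h,\{Y<s,A<A_0\})>p\quad\text{and}\quad\nu(h+f,\{Y>s'\})>p,$$
then \eqref{balls} holds with $x=X^k(h)$ and $x'=X^k(h+f)$, for all large $k$. In that case $t$ stays bounded as $k\to\infty$, and \eqref{compare} yields
$$s'\le s+\xi\big(\sup_Uf-f_U\big).$$
For $f=0$, this says that the conditional law of $Y$ is a point mass, which gives $\Psi$. For general $f$ it is the upper bound in \eqref{weyl}. The lower bound follows by applying the upper bound to $h+f$ and $-f$.
\end{proof}

As $U$ increases to the plane, $F(D)\to D(z,w)$. Hence $D=\Phi(h)$ for a Borel map $\Phi$ satisfying $\Phi(\fh+s)=e^{\xi s}\Phi(\fh)$ for constants $s$. Axiom III concerns all continuous functions at once, so we need a version of \eqref{weyl} whose exceptional set does not depend on $f$.

\begin{lemma}\label{version}
There is a Borel set $\cN\subset H^{-2}_{\rm loc}$, invariant under adding constants and with $\P(h\in\cN)=1$, on which $\Phi$ takes values in length metrics inducing the Euclidean topology, and which has the following property. Suppose $\fh,\fh'\in\cN$, and $\fh'-\fh$ is a continuous function $g$ on an open set $O$. Then, on $O$, the length element of $\Phi(\fh')$ is $e^{\xi g}$ times that of $\Phi(\fh)$.
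\end{lemma}
\begin{proof}
Let $\rho$ be a smooth, radial, compactly supported probability density, and let $\rho_r=r^{-2}\rho(\cdot/r)$. Let $\zeta_r$ be a centered stationary Gaussian field, independent of $h$, whose spectral density at frequency $\omega$ is $1-\hat\rho(r\omega)^2$ times that of the GFF.

Modulo constants, $\rho_r*h+\zeta_r$ has the law of $h$. It converges to $h$ in $L^2$ against each test function as $r\to0$. Approximating $\Psi$ in probability by continuous functions of finitely many such pairings, we obtain
\begin{equation}\label{noise}
\Psi(\rho_r*h+\zeta_r)\longrightarrow\Psi(h)\quad\text{in probability}.
\end{equation}

The spectral density of $\zeta_r$ is bounded below by a positive multiple of $(1+|\omega|^2)^{-1}$. Its Cameron--Martin space thus contains $C_c^\infty$, and the laws of $(v+\zeta_r)|_U$, for smooth $v$, are mutually equivalent. Modulo constants, the law of $h|_U$ is a mixture of them, so it is equivalent to each. Therefore \eqref{weyl} also holds with $v+\zeta_r$ in place of $h$.

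For a deterministic distribution $\fh$, let $\Psi_r(\fh)$ be the smallest median of $\Psi(\rho_r*\fh+\zeta_r)$. By the previous paragraph, for \emph{all} $\fh$ and $\fh'$,
$$\xi\inf_U\rho_r*(\fh'-\fh)\le\log\frac{\Psi_r(\fh')}{\Psi_r(\fh)}\le\xi\sup_U\rho_r*(\fh'-\fh).$$
By \eqref{noise}, there is a sequence $r_i\to0$ such that almost surely $\Psi_{r_i}(h)\to F(\Phi(h))$ for every triple $(U,z,w)$. Let $\cN$ be the set on which these limits hold and $\Phi$ has the properties in Corollary~\ref{limits}(iii).

For $\fh,\fh'$ as in the statement and $\overline U\subset O$, we get
$$e^{\xi\inf_Ug}\le F(\Phi(\fh'))/F(\Phi(\fh))\le e^{\xi\sup_Ug}.$$
If $z$ and $w$ are close enough to a given point of $U$, then $F$ is the distance from $z$ to $w$ for both metrics. Taking $U$ small proves the assertion about lengths.
\end{proof}

We can now finish the proof of the theorem. For $\fh\in\cN$ and continuous $f$, define
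$$D_{\fh+f}=e^{\xi f}\cdot\Phi(\fh).$$
By Lemma~\ref{version} this does not depend on the decomposition, and the internal metric on an open set $O$ depends only on $(\fh+f)|_O$. These maps have analytic graphs. By Lusin's separation theorem and Kuratowski's extension theorem \cite{Kec}, they extend to Borel maps on all distributions. Axioms I--III follow.

Fix $z$, and translate $\phi$ by $\lfloor2^nz\rfloor$. By (H1), the pair $(h(\cdot+z),D(\cdot+z,\cdot+z))$ has the law of $(h,D)$ once the additive constant is renormalized. So $\Phi(h(\cdot+z))=\Phi(h)(\cdot+z,\cdot+z)$ almost surely, which gives Axiom IV.

For $2^i\le r<2^{i+1}$, put $b_r=\lim_ne^{e_{n+i}-e_n}$. The bounds on $b_r$ in Axiom V follow from Corollary~\ref{limits}(ii). For $r=2^i$, the metric $b_r^{-1}e^{-\xi h_{[0,r)^2}}D(r\cdot,r\cdot)$ is the limit in law of $\hat D_{n+i}$. By Corollary~\ref{limits}(iii), the subsequential limit laws form a compact set, and each is carried by metrics inducing the Euclidean topology. Passing to general $r$ and to circle averages involves only a dilation by a factor in $[1,2]$ and the exponential of a centered Gaussian of bounded variance. Axiom V follows.

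By Theorem~\ref{uniq}, $D=\lambda\fD_h$, where $\lambda>0$ may depend on the subsequence.

For general $N$, write $N=\theta_N2^n$ with $\theta_N\in[1,2)$. Then $(h_N,D_N)$ is obtained from $(h_{2^n},D_{2^n})$ by dilating by $\theta_N$ and renormalizing the additive constant. By the scaling relation in Theorem~\ref{uniq}, every sequence $N\to\infty$ has a subsequence along which $(h_N,e^{-e_n}D_N)\to(h,\lambda\fD_h)$ for some $\lambda>0$. Put $z_0=(1,0)$, and define $\fc_N$ by
$$\E\frac{D_N(0,z_0)}{D_N(0,z_0)+\fc_N}=\E\frac{\fD_h(0,z_0)}{\fD_h(0,z_0)+1}.$$
Strict monotonicity forces $e^{-e_n}\fc_N\to\lambda$ along each such subsequence. Hence $(h_N,\fc_N^{-1}D_N)\to(h,\fD_h)$, and $\log\fc_N-e_n$ is bounded. Finally, the scaling relation gives $\fc_N^{-1}D_{2N}\to2^{\xi Q}\fD_h$ in law. Thus $\fc_{2N}/\fc_N\to2^{\xi Q}$, and $\fc_N=N^{\xi Q+o(1)}$.\qed

\section{Proof of Theorem~\ref{GL}}\label{secGL}

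The zero-tilt measure is the limit of the gradient measures on large tori \cite{FS}, which gives (H1). On a torus, the marginal on a square satisfies (H2) with $\kappa=\inf V''$, by Pr\'ekopa's theorem. The limiting marginal has a density by the Gibbs property. The log-concave densities therefore converge almost everywhere \cite[Proposition 2]{CS}, and (H2) passes to the limit. Assumption (H3) is the central limit theorem of \cite{NS,GOS}. It remains to prove (H4), for which we use the following coupling.

\begin{theorem}[{\cite[Theorem 1.2]{Mil}}]\label{miller}
For each $L>0$ there are $C_L,\beta>0$ such that the following holds. Take a lattice square of side $s$, and boundary values bounded by $L(\log s)^L$. The Ginzburg--Landau fields with these boundary values and with zero boundary values can be coupled so that, with probability at least $1-C_Ls^{-\beta}$, their difference is discrete harmonic at distance more than $C_Ls^{1-\beta}$ from the boundary.
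\end{theorem}

For dyadic integers $s<s'$, set
$$G_{s,s'}(x)=\log\frac{\max(|x|,s')}{\max(|x|,s)},\qquad Y(s,s')=\frac1{2\pi}\sum_e\nabla\phi(e)\nabla G_{s,s'}(e).$$
This linear statistic involves only edges within distance one of the annulus $\{s\le|x|\le s'\}$. By summation by parts, it is unchanged if we add to $\phi$ a function that is discrete harmonic on $\{|x|\le s'\}$. Approximate $G_{1,2^K}$ in Dirichlet norm by smooth functions. Then (H3) and \eqref{subg} show that $Y(s,2^Ks)$ converges in law, as $s\to\infty$, to a centered Gaussian of variance $K\log2$.

Let $B'\subset B$ have sides $r$ and $R=2^lr$, and translate them so that $0\in B'$. We may assume that $R$ is large. The statistic $\phi_{B'}-\phi_B-Y(r,R)$ is $C$-Lipschitz. To see this, interpolate linearly on the standard triangulation, so that sums over edges become Dirichlet integrals. The function $G_{r,R}$ differs from its interpolation by $O(1)$ in Dirichlet norm. Its exact Dirichlet pairing is the difference of the circle averages at radii $r$ and $R$. These differ from the two box averages by $C$-Lipschitz functionals, by the trace and Poincar\'e inequalities.

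Fix $K\ge1$ and $\alpha\in(0,1)$. Put $s_i=2^{-(K+4)i}R$, and let $I$ be the largest index with $s_I\ge\max(r,R^\alpha)$. Then $I\le l/K$ and $\log_2(s_I/r)\le K+4+\alpha l$. Let $W_i=Y(s_i,2^Ks_i)$, and write
$$\phi_{B'}-\phi_B=\sum_{i=1}^IW_i+Z.$$
The remainder $Z$ comes from the $I$ annuli between radii $s_{i-1}/16$ and $s_{i-1}$, the annulus between $r$ and $s_I$, and the $C$-Lipschitz term above. Its squared Lipschitz constant is therefore at most $C(\alpha+1/K)l+CK$.

Let $\Lambda_i$ be the lattice square of half-side $s_{i-1}/4$ centered at the origin. Then $W_1,\dots,W_{i-1}$ are determined by the field outside $\Lambda_i$, while $W_i$ depends only on the field well inside it. Let $\cG_i$ be the event that the boundary values of $\Lambda_i$ oscillate by at most $(\log R)^2$. By \eqref{subg} and Lemma~\ref{res}, $\P(\bigcup_i\cG_i^c)$ decays faster than any power of $R$.

Since $\Lambda_i$ has side at least $R^\alpha$, Theorem~\ref{miller} applies on $\cG_i$. On this event, the law of $W_i$ given the field outside $\Lambda_i$ is within $o(1)$ in total variation of its law under zero boundary values. Here $o(1)$ refers to $R\to\infty$, and is uniform in $i$ and in the boundary values. By averaging, the zero-boundary law is within $o(1)$ of the unconditional law. So the conditional law converges, uniformly, to the Gaussian of variance $K\log2$.

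The conditional measure is uniformly log-concave. As in Lemma~\ref{twoset}, $W_i$ thus has conditional Gaussian tails about its median, with variance parameter $CK$. Exponential moments therefore converge as well. For each fixed $\theta>0$ and large $R$,
$$\E\big[e^{\theta W_i}\ \big|\ \phi\text{ outside }\Lambda_i\big]\le2\cdot2^{K\theta^2/2}\quad\text{on }\cG_i.$$
Apply this for $i=I,I-1,\dots,1$. The event $\bigcup_i\cG_i^c$ contributes $o(1)$ by Cauchy--Schwarz, because $\E e^{2\theta\sum_iW_i}\le R^{C_\theta}$. We obtain
$$\E e^{\theta\sum_iW_i}\le2^{l(\theta^2/2+1/K)}+1.$$
For conjugate exponents $p,q>1$, H\"older's inequality and \eqref{subg} now give
$$\E e^{2(\phi_{B'}-\phi_B)}\le C_{p,K,\alpha}\,2^{l(2p+1/K)}\,e^{Cq(\alpha+1/K)l}.$$
Choose $p$ close to one, and then $K$ large and $\alpha$ small. This is (H4).\qed

\end{document}
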